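# A converse to the Le Cam–Birgé theorem for convex density models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Cam and Birgé bounded the risk of density estimation by the Hellinger entropy of the model. Matching lower bounds have required assumptions on likelihood ratios. We show that no such assumption is needed when the model is convex, as mixture models and many shape restricted models are. If $\varepsilon_n$ solves Le Cam's equation for the local entropy and $R_n$ is the minimax risk for the squared Hellinger loss, then
$$C^{-1}R_n\le \varepsilon_n^2\le C\Big[\sum_{j\ge0}R_{2^jn}+\frac1n\Big]$$
with a universal constant $C$. In particular, a convex model has entropy of order $r^{-p}$ if and only if its minimax risk is of order $n^{-2/(2+p)}$. This rate is then attained robustly, and it is also the minimax rate for the Kullback–Leibler loss. The lower bound holds around each point of the model, and a single estimator attains all the local upper bounds. For robust estimators the sum can be replaced by one term, at the price of a factor exponential in the iterated logarithm $\log^*n$, and such a factor is unavoidable. For arbitrary models, a converse holds up to logarithms once nets may depend on a few observations.

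## 1. Introduction

We observe $n$ i.i.d. variables with density $s$ and judge an estimator $\hat s$ by its squared Hellinger loss $h^2(s,\hat s)$. Given a model $\overline S$, the theory of ρ-estimation of Baraud, Birgé and Sart (2017) provides bounds of the form
$$\mathbb E_s[h^2(s,\hat s)]\le C\inf_{\bar s\in\overline S}\big[h^2(s,\bar s)+R(\bar s,n)\big]\quad\text{for all }s.\tag{1}$$
The first term expresses *robustness*. Baraud and Birgé (2016) showed that the second can be far below the minimax risk at some points, which they call *extremal*, and they named this phenomenon *superminimaxity*. The optimality of such bounds has to be checked one model at a time, since the theory has no general lower bound. We ask which feature of a model dictates its risk, globally and near each point.

The classical candidate is metric entropy. Le Cam (1973) and Birgé (1983, 2006) proved that the risk is at most of order $r^2$ as soon as the local entropy, at all scales $r'\ge r$, is a small multiple of $nr'^2$. The usual route to a converse is Fano's inequality. It requires the Kullback–Leibler divergence to be comparable to $h^2$, whereas this divergence is often infinite. The difficulty is real. The uniform densities on $[\theta,\theta+1]$, $\theta\in\mathbb R$, form a model with infinite entropy and risk of order $1/n$: one observation that falls where the likelihood ratio is large can carry an unlimited amount of information.

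Our main result is that convexity alone removes this obstacle. Suppose that we have $m$ observations from an element $f$ of a convex model. By simulating observations from $k-1$ other elements, we obtain about $km$ observations from the average of these $k$ densities, and this average belongs to the model. A good estimate of the average, multiplied by $4k$, dominates $f$ outside a set of small mass. The Hellinger risk at sample size $km$ therefore controls the likelihood ratios larger than $k$. Letting $k$ vary bounds the information carried by the sample.

The earlier converses all restrict the likelihood ratios.

- Birgé (1983), Haussler and Opper (1997) and Yang and Barron (1999) compare the two divergences, under boundedness or moment conditions.
- Shrotriya and Neykov (2023) obtain the exact rate, with an adaptive estimator, for convex classes of uniformly bounded densities containing one density bounded away from zero. Liu and Neykov (2025) treat robust estimation in a similar bounded setting.
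- Jia, Polyanskiy and Wu (2023) prove the comparison of divergences for some classes of Gaussian mixtures, and show that it fails for others.

Without conditions on the ratios, Compton et al. (2026) obtain sharp bounds for mixtures of finitely many given densities, in terms of their number. To our knowledge, no converse was available for general convex models.

Two ingredients of the main proof are borrowed. Bounding information through a sequence of predictions is the method of Yang and Barron. Hiding one instance among simulated copies comes from the direct sum arguments of communication complexity (Bar-Yossef et al., 2004).

Section 2 fixes the setting. Section 3 presents the case of polynomial rates, with decreasing densities as an example. The main result is in Section 4, and its consequences and sharpness are in Section 5. Section 6 deals with arbitrary models. The longer proofs are in Section 7.

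## 2. The statistical setting

Let $\mu$ be a σ-finite measure on a standard Borel space $\mathscr X$, and let $\mathscr L_\mu$ be the set of probability densities with respect to $\mu$. We write $P_t=t\cdot\mu$ and
$$h^2(t,u)=\frac12\int(\sqrt t-\sqrt u)^2d\mu,\qquad \mathrm{KL}(t,u)=\int t\log(t/u)\,d\mu .$$
The space $(\mathscr L_\mu,h)$ is separable. The function $h^2$ is jointly convex, and it is bounded by the total variation distance and by $\mathrm{KL}/2$.

A *model* is a non-empty subset $\overline S$ of $\mathscr L_\mu$. The observations $X_1,\dots,X_n$, $n\ge3$, are i.i.d. with a density $s$ that need not belong to $\overline S$. Estimators take their values in $\mathscr L_\mu$ and may be randomized. By convexity, averaging over the randomization never increases the Hellinger or Kullback–Leibler risk.

### 2.1. ρ-estimators on a countable family

Let $\psi(x)=(x-1)/(x+1)$, $\psi(+\infty)=1$ and $0/0=1$. Set
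$$\mathbf T(t,t')=\frac1{24}\sum_{i=1}^n\psi\Big(\sqrt{(t'/t)(X_i)}\Big)=-\mathbf T(t',t).$$
Given a countable family $V$ of densities and weights $\Delta\ge0$, a *ρ-estimator on $V$* is an element of $V$ that minimizes, within $1$, the criterion
$$\Upsilon(t)=\sup_{t'\in V}[\mathbf T(t,t')-\Delta(t')]+\Delta(t).$$
Constant weights have no effect on $\Upsilon$. By Proposition 3 of Baraud and Birgé (2018), for all densities $s,t,t'$,
$$\int\psi\big(\sqrt{t'/t}\big)dP_s\le4h^2(s,t)-\tfrac38h^2(s,t'),\qquad \int\psi^2\big(\sqrt{t'/t}\big)dP_s\le3\sqrt2\,[h^2(s,t)+h^2(s,t')].$$

**Lemma 1.** *Let $S$ be countable, $\sum_{t\in S}e^{-\Delta(t)}\le1$, $t_0\in S$ and $\xi>0$. With probability at least $1-e^{-\xi}$, simultaneously for all $V\subset S$ containing $t_0$, every ρ-estimator $\hat t$ on $V$ satisfies*
$$h^2(s,\hat t)\le50h^2(s,t_0)+\frac{250}{n}\Big[\Delta(t_0)+\xi+\frac12\Big].$$

*Proof.* Put $a=nh^2(s,t_0)/5$. Since $e^x\le1+x+x^2$ on $[-1,1]$, the two inequalities above give $\mathbb E_s e^{\mathbf T(t_0,t)}\le\exp[a-nh^2(s,t)/125]$. Hence, with probability at least $1-e^{-\xi}$,
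$$\mathbf T(t_0,t)\le a-nh^2(s,t)/125+\Delta(t)+\xi\quad\text{for all }t\in S.$$
On this event, $\Upsilon(t_0)\le a+\xi+\Delta(t_0)$ and $\Upsilon(\hat t)\ge nh^2(s,\hat t)/125-a-\xi-\Delta(t_0)$. We conclude with $\Upsilon(\hat t)\le\Upsilon(t_0)+1$. ∎

### 2.2. Notations, conventions and definitions

The letters $c,C,C'$ denote positive universal constants that may change from line to line. We write $\log^*x$ for the number of times the logarithm must be applied to $x$ to reach a value at most $1$. For $B\subset\mathscr L_\mu$, set
$$R_n(B)=\inf_{\hat s}\sup_{s\in B}\mathbb E_s[h^2(s,\hat s)],\qquad \widetilde R_n(B)=\sum_{j\ge0}R_{2^jn}(B).$$
We omit the argument when $B=\overline S$. The minimax risk on $\overline S$ for the loss $\mathrm{KL}(s,\hat s)$ is $R_n^{\rm KL}$.

The ball $B(\bar s,r)=\{t\in\overline S:h(t,\bar s)\le r\}$ is convex when $\overline S$ is. We denote by $\mathcal N(r)$ the least number of such balls, centred in $\overline S$, that cover $\overline S$.

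**Definition 1.** The *local entropy* $H(\bar s,r)\in[0,+\infty]$ is the logarithm of the largest number of points of $B(\bar s,r)$ with mutual distances greater than $r/300$. The *critical radius* at $\bar s$ is
$$\varepsilon_n(\bar s)=n^{-1/2}\vee\sup\{r>0: H(\bar s,r)>10^{-5}nr^2\},$$
with $\sup\varnothing=0$. We set $\overline H(r)=\sup_{\bar s}H(\bar s,r)$ and $\varepsilon_n=\sup_{\bar s}\varepsilon_n(\bar s)$.

The two numerical constants are chosen for the upper bound. The lower bounds hold for any other choice.

## 3. Polynomial rates

The following consequence of the main result involves only the ordinary entropy.

**Theorem 1.** *Let $\overline S$ be any convex model, $p>0$ and $\alpha=2/(2+p)$. The following are equivalent.*

1. $R_n=O(n^{-\alpha})$.
2. $\log\mathcal N(r)=O(r^{-p})$ *as* $r\to0$.
3. *There are a constant $A$ and estimators such that, for all $n$, $s\in\mathscr L_\mu$ and $\xi>0$,*
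$$\mathbb P_s\Big[h^2(s,\hat s)\le A\big(h^2(s,\overline S)+n^{-\alpha}+\xi/n\big)\Big]\ge1-e^{-\xi}.$$
4. $R_n^{\rm KL}=O(n^{-\alpha})$.

*Moreover, $R_n\asymp n^{-\alpha}$ if and only if $\log\mathcal N(r)\asymp r^{-p}$.*

The implications from 2 to 3 and from 3 to 1 are classical, and that from 4 to 1 is immediate. What is new is that 1 implies the other three. On a convex model, a polynomial rate achieved by any estimator, however fragile, is also achieved by a robust estimator with exponential deviations.

As an illustration, fix $0\le a<1<b$ and $A\ge2$. Let $\overline S$ consist of the non-increasing densities on $(0,+\infty)$ such that $s(x)\le A\min(x^{-a},x^{-b})$. These densities may be unbounded, and their mutual divergences may be infinite.

On $[2^k,2^{k+1})$, $k\in\mathbb Z$, the function $\sqrt s$ is monotone and bounded by $2^{-k/2}\sigma_k$, where $\sigma_k^2=2^kA\min(2^{-ka},2^{-kb})$. Such functions have $\mathbb L_2$-entropy at most $C\sigma_k/r_k$ at scale $r_k$ (van der Vaart and Wellner, 1996, Theorem 2.7.5). Taking $r_k^2=r^2\sigma_k/\sum_i\sigma_i$ gives $\log\mathcal N(r)=O(1/r)$. The lower bound of order $n^{-2/3}$ for bounded decreasing densities on $[0,1]$ goes back to Birgé (1987). Theorem 1 therefore shows that the minimax Kullback–Leibler risk on $\overline S$ is exactly of order $n^{-2/3}$.

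## 4. The main result

We start with the upper bound, which does not use convexity. The estimator is a sequence of ρ-estimators on shrinking nets. The construction follows Le Cam (1973) and the adaptive procedures of Neykov (2022) and of Shrotriya and Neykov (2023).

**Theorem 2.** *For every model $\overline S$ there is an estimator $\hat s$, with values in a countable subset of $\overline S$, such that for all $s\in\mathscr L_\mu$, $\bar s\in\overline S$ and $\xi>0$,*
$$\mathbb P_s\Big[h^2(s,\hat s)\le C\big(h^2(s,\bar s)+\varepsilon_n^2(\bar s)+\xi/n\big)\Big]\ge1-e^{-\xi}.$$
*In particular, (1) holds with $R(\bar s,n)=\varepsilon_n^2(\bar s)$.*

This estimator has risk at most $C\varepsilon_n^2(\bar s)$ on the ball of radius $\varepsilon_n(\bar s)$ around each point $\bar s$. Our main theorem gives the corresponding lower bounds, which apply even to an estimator designed for one such ball.

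**Theorem 3.** *Let $\overline S$ be any convex model, $\bar s\in\overline S$ and $B=B(\bar s,\varepsilon_n(\bar s))$.*

*(a) We have*
$$\varepsilon_n^2(\bar s)\le C\Big[\sum_{j\ge0}R_{2^jn}(B)+\frac1n\Big].$$

*(b) Let $L\ge1$ and $\eta\ge0$. If an estimator based on $n$ observations satisfies*
$$\mathbb E_s[h^2(s,\hat s)]\le Lh^2(s,B)+\eta\quad\text{for all }s\in\mathscr L_\mu,\tag{2}$$
*then*
$$\varepsilon_n^2(\bar s)\le(32L)^{\log^*n+C}\,\eta+\frac Cn .$$

The sum in (a) is of the order of its first term when the local risk decreases at a polynomial speed. Part (b) needs no regularity at all, and $\log^*n\le4$ for $n\le10^{10^6}$. Section 5.4 shows that neither the sum nor the factor in (b) can be removed.

**Remark 1.** These theorems concern superminimaxity that holds over a whole neighbourhood of $\bar s$, of the size of the estimation error. They are informative for totally bounded models. One can always do better at a few chosen points, even in a model that is not totally bounded, such as the set of all decreasing densities. Section 6 describes which choices are possible.

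## 5. Applications

### 5.1. The minimax risk

**Corollary 1.** *Let $\overline S$ be a convex model with more than one point.*

1. $C^{-1}R_n\le\varepsilon_n^2\le C[\widetilde R_n+1/n]$.
2. *If $\sum_{j\ge0}\varepsilon_{2^jn}^2\le A\varepsilon_n^2$ for all $n$, then $R_n+1/n\ge c_A\varepsilon_n^2$, where $c_A>0$ depends only on $A$.*
3. *If $R_n=O(n^{-\alpha})$ for some $\alpha\in(0,1]$, then $\limsup_nR_n/\varepsilon_n^2\ge c\alpha$.*
4. *The quantities $1+\sup_r\overline H(r)$ and $1+\sup_{n\ge3}nR_n$ agree up to universal factors.*

Thus the Le Cam–Birgé bound cannot be improved in order on any convex model that admits a polynomial rate. The rate is parametric exactly when the metric dimension $\sup_r\overline H(r)$ is finite.

*Proof.* Item 1 follows from Theorems 2 and 3.

For item 2, let $E_i=\sum_{j\ge i}\varepsilon^2_{2^jn}$. The assumption gives $E_{i+1}\le(1-1/A)E_i$. Hence
$$\widetilde R_n\le JR_n+CA(1-1/A)^J\varepsilon_n^2,$$
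and we choose $J$ large in terms of $A$.

For item 3, the sequence $m^{\alpha/2}R_m$ is positive and tends to zero. For infinitely many $n$, its maximum over $m\ge n$ is therefore attained at $m=n$. For these $n$ we have $\widetilde R_n\le CR_n/\alpha$. Also $R_n\ge c/n$ for large $n$, by the two-point bound on a segment of $\overline S$.

For item 4, $\overline H\le D$ implies $\varepsilon_n^2\le C(1+D)/n$. Conversely, if $nR_n\le D$ for all $n\ge3$, then $\varepsilon_n^2\le C(1+D)/n$ by item 1. Given $r<300$, take the least $n\ge3$ with $C(1+D)/n<r^2$. Then $\overline H(r)\le10^{-5}nr^2\le C'(1+D)$. For $r\ge300$ we have $\overline H(r)=0$. ∎

### 5.2. The Kullback–Leibler loss

The two losses need not be comparable on a convex model. The minimax risks are comparable in the following sense.

**Theorem 4.** *For every convex model,*
$$2R_{2n}\le R^{\rm KL}_{2n}\le C\Big[\sum_{j\ge0}R_{2^jn}+\frac1n\Big].$$

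### 5.3. Mixtures

The set of mixtures $\int k_\theta\,dG(\theta)$ is convex whenever $G$ ranges over a convex set, whatever the kernel. This covers decreasing, convex decreasing and completely monotone densities under moment or envelope constraints.

It also covers Gaussian location mixtures on $\mathbb R^d$ whose mixing distribution satisfies $G(|\theta|>x)\le e^{-x^2/(2K^2)}$. Jia, Polyanskiy and Wu (2023) characterized the risk by the entropy for $K<1$, and showed that their comparison of divergences fails for $K>1$. For every $K$ one has $R_n=O((\log n)^{d+1}/n)$ (Saha and Guntuboyina, 2020). Items 1 and 3 of Corollary 1 therefore apply for every $K$, and Theorem 4 gives the same upper bound for $R_n^{\rm KL}$.

### 5.4. Two counterexamples

**Proposition 1.** *For every large enough $n$ there are two convex models, on finite sample spaces, that satisfy $\varepsilon_n(\bar s)\ge1$ at all their points and have the following properties.*

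*(a) The first has $R_n\le6n^{-1/2}$.*

*(b) The second admits an estimator such that, for all $s$,*
$$\mathbb E_s[h^2(s,\hat s)]\le C\big[h^2(s,\overline S)+2^{-(\log^*n)/4}\big].$$

At a fixed sample size, the minimax risk on a convex model can thus be polynomially smaller than $\varepsilon_n^2$. For robust estimators, with $L$ a large enough fixed constant, the largest possible gap is $\exp[\Theta(\log^*n)]$.

## 6. Arbitrary models

Without convexity, entropy is not necessary. It becomes so if the net may depend on a few observations. The following notion is the Hellinger version of the compression schemes of Ashtiani et al. (2020).

**Definition 2.** A *decoder* $\Phi$ is a measurable map that assigns a density to each pair $(z,w)$ made of a finite sequence in $\mathscr X$ and a finite binary word. The *degree* $d_\Phi(s,n)$ of a density $s$ is the least integer $d\ge1$ with the following property. With probability at least $1/2$, an $n$-sample from $s$ has a subsequence $z$ of length at most $d$ such that
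$$h^2(s,\Phi(z,w))\le d/n$$
for some word $w$ of length at most $d\log n$.

**Theorem 5.** *(a) Let $\hat s_k$, $0\le k<n$, be arbitrary estimators, with $\hat s_k$ based on $k$ observations. There is a decoder $\Phi$ such that*
$$d_\Phi(s,n)\le C\Big(1+\sum_{k<n}\mathbb E_s[h^2(s,\hat s_k)]\Big)\quad\text{for all }s\in\mathscr L_\mu.$$

*(b) For every decoder $\Phi$ there is an estimator, based on $2n\lceil\log_2n\rceil$ observations, such that $\mathbb E_s[h^2(s,\hat s)]\le Cd_\Phi(s,n)/n$ for all $s\in\mathscr L_\mu$.*

Part (b) is essentially the argument of Ashtiani et al. Part (a) is its converse, and it parallels a result of David, Moran and Yehudayoff (2016) for classification. Writing $d_n=\inf_\Phi\sup_{s\in\overline S}d_\Phi(s,n)$, we obtain for every model
$$c\,R_{2n\lceil\log_2n\rceil}\le\frac{d_n}{n}\le\frac Cn\Big(1+\sum_{k<n}R_k\Big).$$

The theorem also gives a converse to the link between extremal points and superminimaxity. Suppose that some estimators satisfy (1) at each sample size $k\ge1$, with $R(\bar s,k)=d(\bar s)/k$ and $d(\bar s)\ge1$. Then a single decoder gives
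$$d_\Phi(s,n)\le C\inf_{\bar s}\big[nh^2(s,\bar s)+d(\bar s)\log n\big],$$
and (b) recovers (1) up to logarithms. In this sense, every instance of superminimaxity comes from points of small degree.

## 7. Proofs

### 7.1. Preliminaries

We use the elementary inequality
$$u\log u-u+1\le\big(2+\log(u\vee1)\big)(\sqrt u-1)^2,\qquad u\ge0.\tag{3}$$
Inequalities of this type are standard; see Birgé and Massart (1998, Lemma 5). With $v=\sqrt u$, it reads $\log v\le(3v-1)(v-1)/(2v^2)$ for $v\le1$ and $\log v\le(3v-1)(v-1)/(4v-2)$ for $v\ge1$. Both are equalities at $v=1$. The derivative of the right side minus the left side is $-(v-1)^2/v^3$ in the first case and $(v-1)^2(3v-1)/[v(2v-1)^2]$ in the second, which proves (3).

**Lemma 2.** *For all densities $f,q$ and all $\tau\ge1$,*
$$P_f(f>4q)\le8h^2(f,q),\tag{4}$$
$$\mathrm{KL}(f,q)\le2(2+\log\tau)h^2(f,q)+2\sum_{j\ge0}P_f(f>4^j\tau q).\tag{5}$$

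*Proof.* On $\{f>4q\}$ we have $(\sqrt f-\sqrt q)^2\ge f/4$, which gives (4). For (5), we may assume that $P_f(q=0)=0$. Integrate (3) with $u=f/q$ against $P_q$. Then use
$$\log(u\vee1)\le\log\tau+2\sum_{j\ge0}\mathbf 1_{u>4^j\tau}$$
and the fact that $(\sqrt f-\sqrt q)^2\le f$ on $\{f>q\}$. ∎

**Lemma 3.** *Let $f$ and $g$ be within distance $r$ of $\bar s$, and let $0<\lambda\le1$. Set $f'=(1-\lambda)\bar s+\lambda f$ and $g'=(1-\lambda)\bar s+\lambda g$. Then $h^2(f',\bar s)\le\lambda r^2$ and $h(f',g')\ge\lambda h^2(f,g)/(11r)$.*

*Proof.* The first claim follows from convexity. Let $\Lambda(u,v)=\int(u-v)^2/(u+v)\,d\mu$. This functional is subadditive, and $2h^2\le\Lambda\le4h^2$ on densities. Put
$$u=2\bar s,\qquad v=f+g,\qquad I=\int\frac{(f-g)^2}{u+v}\,d\mu.$$
Then $\Lambda(f',g')\ge\lambda^2I$. Also $I\le\Lambda(f,g)\le16r^2$ and $\Lambda(u,v)\le8r^2$. Since
$$\frac1v=\frac2{u+v}+\frac{u-v}{v(u+v)}\qquad\text{and}\qquad|f-g|\le v,$$
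the Cauchy–Schwarz inequality gives
$$2h^2(f,g)\le\Lambda(f,g)\le2I+\sqrt{I\Lambda(u,v)}\le11r\sqrt I .$$
We conclude with $h(f',g')\ge\lambda\sqrt I/2$. ∎

We denote mutual information by $\mathcal I$. Let $f$ be uniform on $M$ densities with mutual distances at least $\delta$, and let $q$ be a random density. The point nearest to $q$ can differ from $f$ only if $h(f,q)\ge\delta/2$. By Markov's and Fano's inequalities,
$$\mathbb E[h^2(f,q)]\le\delta^2/8\quad\text{implies}\quad\log M\le2\,\mathcal I(f;q)+2\log2.\tag{6}$$

### 7.2. Proof of Theorem 2

Let $r_j=2^{-j}$. Let $S_j$ be a maximal subset of $\overline S$ with mutual distances greater than $r_j/100$; it is countable. Start from any point $\hat s_0\in\overline S$. Define $\hat s_{j+1}$ as a ρ-estimator, with constant weights, on the non-empty set $V_j=S_j\cap B(\hat s_j,2r_j)$. Stop at the first $j$ with $r_j\le n^{-1/2}$, and call the result $\hat s$. At every stage, $h(\hat s_j,\hat s)\le4r_j$.

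Put $\varrho^2=10^4[h^2(s,\bar s)+\varepsilon_n^2(\bar s)+\xi/n]$, and consider $j$ with $r_j\ge\varrho$. By Definition 1, the set $S=S_j\cap B(\bar s,3r_j)$ satisfies $\log|S|\le9\cdot10^{-5}nr_j^2$. It contains a point $t_j$ with $h(t_j,\bar s)\le r_j/100$, and then $h(s,t_j)\le r_j/50$.

If $h(\hat s_j,\bar s)\le r_j$, then $t_j\in V_j\subset S$. Apply Lemma 1 with $\Delta=\log|S|$ and $\xi_j=nr_j^2/5000$, noting that $nr_j^2\ge10^4$. Outside an event of probability at most $e^{-\xi_j}$, the inequality $h(\hat s_j,\bar s)\le r_j$ implies $h^2(s,\hat s_{j+1})\le0.11r_j^2$. This in turn gives $h(\hat s_{j+1},\bar s)\le r_{j+1}$.

The numbers $\xi_j$ form a geometric sequence of ratio 4 and are all at least $2(1+\xi)$. The exceptional events thus have total probability at most $e^{-\xi}$. Outside them, induction from $h(\hat s_0,\bar s)\le1$ gives $h(\hat s_j,\bar s)\le r_j$ at the first $j$ with $r_j<\varrho$. Hence $h(\hat s,\bar s)\le5\varrho$. ∎

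### 7.3. Proof of Theorem 3

Until the last step, $B$ is any convex set of densities that contains $\bar s$ and lies within distance $r$ of it. We call a density *central* if it is within distance $2r$ of $\bar s$. Mixtures of central densities are central. Replacing a non-central value of an estimator by $\bar s$ does not increase its distance to any point of $B$.

**Lemma 4.** *Let $f_1,\dots,f_k,q$ be random densities such that the pairs $(f_i,q)$ all have the same law, and let $\bar f=k^{-1}\sum_if_i$. Then*
$$\mathbb E\big[P_{f_1}(f_1>4kq)\big]\le8\,\mathbb E[h^2(\bar f,q)].$$

*Proof.* Since $\{f_i>4kq\}\subset\{\bar f>4q\}$, the left side is at most
$$\frac1k\sum_i\mathbb E\big[P_{f_i}(\bar f>4q)\big]=\mathbb E\big[P_{\bar f}(\bar f>4q)\big].$$
Apply (4). ∎

**Lemma 5.** *Let $f$ be drawn from a prior with finite support in $B$, and let $m,j\ge0$ be integers. There is a randomized estimator $q$ with central values, based on $m$ observations from $f$, such that*
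$$\mathbb E\big[P_f(f>2^{j+3}q)\big]\le32R_{2^j(m+1)}(B).$$

*Proof.* Put $k=2^{j+1}$ and $N=2^j(m+1)$. If $B$ is a single point, take $q=\bar s$. Otherwise $R_N(B)>0$, and we fix an estimator with central values whose risk on $B$ is at most $2R_N(B)$.

Let $f_1=f$, and let $f_2,\dots,f_k$ be further independent draws from the prior. Draw $N$ independent labels uniformly from $\{1,\dots,k\}$. For each label, draw one observation from the corresponding $f_i$. Given the $f_i$, this is an $N$-sample from $\bar f$, which belongs to $B$. Let $q$ be the value of the estimator on this sample. Lemma 4 gives
$$\mathbb E\big[P_f(f>4kq)\big]\le16R_N(B).$$

The number $N_1$ of labels equal to 1 has mean $(m+1)/2$. The event $\{N_1\le m\}$ therefore has probability at least $1/2$, and it is independent of $f$. Conditioning on it at most doubles the last expectation. Under this conditioning, $q$ requires at most $m$ observations from $f$, and everything else can be simulated. ∎

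**Proposition 2.** *There is a universal constant $C_1\ge1$ with the following property. Suppose that $B$ contains $M$ points with mutual distances at least $\delta$.*

*(a) If $R_n(B)<\delta^2/8$, then $\log M\le C_1[1+nr^2+n\widetilde R_n(B)]$.*

*(b) If some estimator satisfies (2) and $(32L)^{\log^*n+C_1}\eta\le\delta^2$, then $\log M\le C_1[1+nr^2]$.*

Throughout the proof, $f$ is uniform on these $M$ points.

*Proof of (a).* Given $f$, let $X_1,\dots,X_n$ be i.i.d. with density $f$. Fix $m<n$. For each $j$, let $q_j$ be the estimator of Lemma 5 based on $X_1,\dots,X_m$, and set
$$q=\sum_{j\ge0}2^{-j-1}q_j.$$
Then $h(f,q)\le3r$ and $\{f>4^{j+2}q\}\subset\{f>2^{j+3}q_j\}$.

Let $J=\lceil\log_2(n/(m+1))\rceil$, so that $2^j(m+1)\ge2^{j-J}n$. Inequality (5) with $\tau=4^{J+2}$ gives
$$\mathbb E[\mathrm{KL}(f,q)]\le C(1+J)r^2+64\sum_{j\ge J}R_{2^j(m+1)}(B)\le C\big[(1+J)r^2+\widetilde R_n(B)\big].$$
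The posterior predictive density minimizes the expected divergence. The left side is therefore at least $\mathcal I(f;X_{m+1}\mid X_1,\dots,X_m)$. Summing over $m$ and using $\sum_{m<n}\log(n/(m+1))\le n$, we get
$$\mathcal I(f;X_1,\dots,X_n)\le Cn\big[r^2+\widetilde R_n(B)\big].$$
Now apply (6) to an estimator whose risk on $B$ is at most $\delta^2/8$. ∎

*Proof of (b).* Let $\tilde s$ be the central version of the estimator in (2). For $\bar f\in B$ and any density $\bar g$, the triangle inequality gives
$$\mathbb E_{\bar g}[h^2(\bar f,\tilde s)]\le4Lh^2(\bar f,\bar g)+2\eta.\tag{7}$$
We construct successive random densities $q$ that dominate $f$ with smaller and smaller ratios, while carrying little information about $f$.

*One step.* Suppose that $q$ is a random central density and that $\tau\ge4$. Set $\beta=\mathbb E[P_f(f>\tau q)]$, and define the density
$$g=f\,\mathbf 1_{f\le\tau q}+P_f(f>\tau q)\,q .$$
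Then $h^2(f,g)\le P_f(f>\tau q)$. By (4), this implies $h(g,q)\le(1+\sqrt8)h(f,q)\le12r$. Since $g\le(\tau+1)q$, inequality (5) gives
$$\mathrm{KL}(g,q)\le Cr^2\log\tau.$$

Given $k\ge1$, take $k$ independent copies $(f_i,q_i,g_i)$ of $(f,q,g)$, the first being the original one. Draw an $n$-sample from $\bar g=k^{-1}\sum_ig_i$ by means of uniform labels, and let $q'$ be the value of $\tilde s$ on it. By convexity, $\mathbb E[h^2(\bar f,\bar g)]\le\beta$. Hence (7) and Lemma 4 give
$$\mathbb E[h^2(\bar f,q')]\le4L\beta+2\eta,\qquad\mathbb E[P_f(f>4kq')]\le32L\beta+16\eta.\tag{8}$$
The density $q'$ is a function of the observations with label 1 and of variables independent of $(f,q)$. Given $(f,q)$, these observations are i.i.d. with density $g$, and their expected number is $n/k$. Therefore
$$\mathcal I(f;q')\le\mathcal I(f;q)+\frac nk\,\mathbb E[\mathrm{KL}(g,q)]\le\mathcal I(f;q)+\frac{Cnr^2\log\tau}{k}.\tag{9}$$

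*Iteration.* Condition (2) implies $R_n(B)\le\eta$. Apply Lemma 5 with $m=0$ and $n\le2^j<2n$. It provides a central $q^{(0)}$, independent of $f$, for which $\beta_0\le32\eta$ at the threshold $\tau_0=16n$.

As long as $\tau_i>10^3$, perform the step with $k_i=\lceil\log^2\tau_i\rceil$ and set $\tau_{i+1}=4k_i$. Let $J$ be the number of these steps. The numbers $u_i=\log\tau_i$ satisfy $u_{i+1}\le\log(4u_i^2+4)$. It follows that $u_{i+1}\le0.8u_i$ for $i<J$, and that $u_{i+1}/4\le\log(u_i/4)$ whenever $u_i\ge44$. Consequently
$$J\le\log^*n+C\qquad\text{and}\qquad\sum_{i<J}\frac1{u_i}\le C.$$
By (8) and (9),
$$\beta_J+\eta\le33(32L)^J\eta\qquad\text{and}\qquad\mathcal I(f;q^{(J)})\le Cnr^2.$$

Perform one last step with $k=1$. Since $\tau_J\le10^3$, it produces a density $q'$ with
$$\mathcal I(f;q')\le Cnr^2\qquad\text{and}\qquad\mathbb E[h^2(f,q')]\le(32L)^{J+2}\eta.$$
The last quantity is at most $\delta^2/8$ if $C_1$ is large enough, and (6) concludes. ∎

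*End of the proof of Theorem 3.* We may assume that $\varepsilon_n(\bar s)>n^{-1/2}$. Take any $r$ with $H(\bar s,r)>10^{-5}nr^2$, so that $r\le\varepsilon_n(\bar s)$. Choose $M$ points of $B(\bar s,r)$ with mutual distances greater than $r/300$, where $\log M>10^{-5}nr^2$.

Move these points towards $\bar s$ as in Lemma 3, with $\lambda=10^{-5}/(2C_1)$. The new points lie in the convex set $B'=B(\bar s,\sqrt\lambda\,r)\subset B$. Their mutual distances are at least $\delta=10^{-6}\lambda r$. We have $R_m(B')\le R_m(B)$ for all $m$, and (2) remains true with $B'$ in place of $B$.

Apply Proposition 2 to $B'$. Its term $C_1n\lambda r^2$ is half of $10^{-5}nr^2$. Part (a) thus shows that
$$R_n(B)\ge cr^2\qquad\text{or}\qquad nr^2\le C[1+n\widetilde R_n(B)].$$
Part (b) shows that
$$(32L)^{\log^*n+C_1}\eta>cr^2\qquad\text{or}\qquad nr^2\le C.$$
Taking the supremum over $r$ proves both assertions. ∎

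### 7.4. Proof of Theorem 4

The first inequality follows from $2h^2\le\mathrm{KL}$. For the second, we may assume that $\overline S$ has more than one point and that $\widetilde R_n<+\infty$. Then $\varepsilon_m\to0$ by Corollary 1, so $\overline H(r)$ is finite for every $r$. From Definition 1,
$$\log\mathcal N(r/300)\le\log\mathcal N(r)+\overline H(r),\qquad\overline H(r)\le\log\mathcal N(r/600),\qquad\mathcal N(1)=1.\tag{10}$$
Hence $\overline S$ is totally bounded.

*Uniform domination on a ball.* Fix $t\in\overline S$ and integers $i,j\ge0$, and let $B=B(t,2^i\varepsilon_n)$. We claim that there is an estimator $q_{t,i,j}$, based on $n$ observations and with values within distance $2^{i+1}\varepsilon_n$ of $t$, such that
$$\mathbb E_f\Big[\int(f-2^{j+3}q_{t,i,j})_+\,d\mu\Big]\le33R_{2^jn}\quad\text{for all }f\in B.\tag{11}$$

Let $F$ be a finite $\gamma$-net of $B$ in $\mathbb L_1(\mu)$. For the loss in (11), the risk vectors of randomized estimators with such values form a convex subset of $[0,1]^F$. By Lemma 5, every prior on $F$ has Bayes risk at most $32R_{2^jn}$. The finite-dimensional minimax theorem gives an estimator whose risk is at most $32R_{2^jn}+\gamma$ on $F$. Passing from a point of $F$ to a neighbour in $B$ changes the risk by at most $(n+1)\gamma$. A small enough $\gamma$ proves (11).

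*The estimator.* Compute the estimator $\hat t$ of Theorem 2 from the first $n$ observations. From the other $n$, compute
$$q=\frac7{16}\sum_{i,j\ge0}8^{-i}2^{-j}q_{\hat t,i,j}.$$
By convexity, $h^2(\hat t,q)\le7\varepsilon_n^2$.

Let $s\in\overline S$, and let $i$ be the least non-negative integer with $h(s,\hat t)\le2^i\varepsilon_n$. Then $h(s,q)\le2^{i+2}\varepsilon_n$. For $\tau=40\cdot8^i$,
$$P_s(s>4^j\tau q)\le P_s(s>2^{j+4}q_{\hat t,i,j})\le2\int(s-2^{j+3}q_{\hat t,i,j})_+\,d\mu .$$
By (5) and (11),
$$\mathbb E_s[\mathrm{KL}(s,q)\mid\hat t]\le C\big[(1+i)4^i\varepsilon_n^2+\widetilde R_n\big].$$
The deviation bound of Theorem 2 and $n\varepsilon_n^2\ge1$ give $\mathbb E_s[(1+i)4^i]\le C$. Corollary 1 concludes. ∎

### 7.5. Proof of Theorem 1

By (10), assertion 2 is equivalent to $\sup_rr^p\overline H(r)<+\infty$. By Definition 1, arguing as for item 4 of Corollary 1, this is equivalent to $\varepsilon_n^2=O(n^{-\alpha})$. Hence 2 implies 3 by Theorem 2, and 3 implies 1 by integration. Corollary 1 shows that 1 implies 2. Theorem 4 shows that 1 and 4 are equivalent.

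Suppose now that $\log\mathcal N(r)\asymp r^{-p}$. For a large enough fixed integer $k$ and all small $r$, (10) gives
$$\sum_{i<k}\overline H(300^{-i}r)\ge\log\mathcal N(300^{-k}r)-\log\mathcal N(r)\ge r^{-p}.$$
Taking for $r$ a small multiple of $n^{-\alpha/2}$ shows that $\varepsilon_n^2\asymp n^{-\alpha}$. Since $\alpha<1$, items 1 and 2 of Corollary 1 give $R_n\asymp n^{-\alpha}$.

Conversely, suppose that $R_n\asymp n^{-\alpha}$. Let $a>0$ be such that $\log\mathcal N(r)\le ar^{-p}$ for arbitrarily small values of $r$. Apply Lemma 1 to an $r$-net, with $n=\lceil ar^{-2-p}\rceil$. For these values of $r$, when small enough, we get $R_n\le Cr^2$ and hence $n^\alpha R_n\le Ca^\alpha$. So $a$ cannot be arbitrarily small, which is the required lower bound on $\log\mathcal N$. ∎

### 7.6. Proof of Proposition 1

Let $\Theta$ be a set with $2^n$ elements. For $T\ge2$, let $\pi^T$ be the law of a random subset $x\subset\Theta$ that contains each element independently with probability $1/T$. Let $P_\theta^T$ be this law conditioned on $\theta\in x$. Its density with respect to $\pi^T$ is $T\mathbf 1_{\theta\in x}$. For a probability $w$ on $\Theta$, set $P^T_w=\sum_\theta w_\theta P^T_\theta$.

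Note that $h^2(P^2_\theta,P^2_{\theta'})=1/2$ for $\theta\ne\theta'$. In both models, the elements are indexed by $w$ and give weight at least $1/2$ to $P^2_w$, on a separate part of the sample space. Hence $H(\bar s,1)\ge n\log2$ and $\varepsilon_n(\bar s)\ge1$.

*(a)* On the disjoint union of $2^\Theta$ and $\Theta$, consider the distributions $(1-\delta)P^2_w+\delta w$, with $\delta=n^{-1/2}$. Let $N$ be the number of observations in $\Theta$, and let $\hat w$ be their empirical distribution. We use the estimator $P^2_{\hat w}$, with $\hat w$ arbitrary if $N=0$. Given $N\ge1$, its expected squared distance to $P^2_w$ is at most
$$\int\frac{\mathbb E[(\hat w(x)-w(x))^2\mid N]}{w(x)}\,d\pi^2(x)\le\frac1N.$$
The risk is therefore at most $2\delta+4\,\mathbb E[1/(N+1)]\le6n^{-1/2}$.

*(b)* The model has several layers of decreasing mass. The observations of each layer identify the components needed to estimate the preceding one.

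*The model.* Put $J=\lfloor(\log^*n)/4\rfloor$ and $\eta=2^{-J}$. Define
$$T_0=2,\qquad k_\ell=4^JT_\ell,\qquad T_{\ell+1}=2^{k_\ell^5}.$$
For large $n$ we have $k_0\ge128$, $\log^*k_0\le J$ and $\log^*k_{\ell+1}\le\log^*k_\ell+2$. It follows that $k_J\le\log n$.

The sample space consists of $J+1$ disjoint copies of $2^\Theta$. On the $\ell$-th copy, write $\pi_\ell$ and $P_{\theta,\ell}$ for $\pi^{T_\ell}$ and $P_\theta^{T_\ell}$. Let $a_\ell=2^{-\ell-1}$ for $\ell<J$, and $a_J=\eta$. The model consists of the distributions
$$f_w=\sum_{\ell=0}^Ja_\ell\sum_\theta w_\theta P_{\theta,\ell}.$$

*The estimator.* For $\ell<J$, set $m_\ell=\lceil4n/k_\ell^5\rceil$ and $N_\ell=16k_\ell^2m_\ell$. Then $m_\ell\ge4n/\log n$ and $N_\ell\le n/k_\ell^2$. Let $\Theta_\ell$ be the set of $\theta$ such that $\{\theta\}$ is the intersection of some of the first $N_\ell$ observations, viewed as subsets of $\Theta$. Thus $|\Theta_\ell|\le2^{N_\ell}$.

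The candidates are the distributions
$$t=\sum_{\ell<J}a_\ell\Big[\sum_\theta v_{\theta,\ell}P_{\theta,\ell}+\Big(1-\sum_\theta v_{\theta,\ell}\Big)\pi_\ell\Big]+a_J\pi_J .$$
Here each $v_{\cdot,\ell}$ is a sub-probability carried by at most $k_\ell$ points of $\Theta_\ell$, with values that are multiples of $1/n$. The logarithm of the number of candidates is at most
$$\sum_{\ell<J}k_\ell[N_\ell+\log(n+1)]\le2\eta n.$$
The candidates depend only on the first half of the sample. We select one by a ρ-estimator computed from the second half.

*Identifying the components.* Fix $s$ and $f=f_w$, and let $E=\{f>4s\}$. By (4), $P_f(E)\le8h^2(s,f)$. Call $\theta$ *good for $\ell$* if $w_\theta\ge1/k_\ell$ and $P_{\theta,\ell+1}(E)\le1/2$.

Since $s\ge f\mathbf 1_{E^c}/4$, the density $s$ is a mixture. For a good $\theta$, one of its components is $P_{\theta,\ell+1}(\cdot\mid E^c)$, with weight at least
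$$w_\theta a_{\ell+1}/8\ge1/(8k_\ell^2).$$
By Chernoff's bound, at least $m_\ell$ of the first $N_\ell$ observations come from this component, except with probability $e^{-m_\ell/4}$. The first $m_\ell$ of them share an element other than $\theta$ with probability at most $2^n(2/T_{\ell+1})^{m_\ell}\le2^{-n}$.

There are at most $2\log n$ good pairs $(\theta,\ell)$. With probability at least $1-\eta$, each $\Theta_\ell$ therefore contains all the points that are good for $\ell$.

*Approximation.* On this event, let $v_{\theta,\ell}$ be $w_\theta$ rounded down to a multiple of $1/n$ if $\theta$ is good for $\ell$, and zero otherwise. In layer $\ell<J$, the total variation error has three sources.

- Rounding contributes at most $k_\ell/n\le\eta$.
- The points with $w_\theta<1/k_\ell$ contribute at most $(T_\ell\sum w_\theta^2)^{1/2}\le(T_\ell/k_\ell)^{1/2}=\eta$, the sum being over these points. Indeed, under $\pi_\ell$ the variables $T_\ell\mathbf 1_{\theta\in x}-1$ are independent and centred, with variance less than $T_\ell$.
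- The other points that are not good have total weight at most $2\sum_\theta w_\theta P_{\theta,\ell+1}(E)$.

Multiply by $a_\ell\le2a_{\ell+1}$, sum over $\ell$, and add $\eta$ for the last layer. This gives
$$h^2(f,t)\le4P_f(E)+3\eta\le32h^2(s,f)+3\eta.$$
Lemma 1 then yields $\mathbb E_s[h^2(s,\hat s)]\le C[h^2(s,f)+\eta]$, for every $f$ in the model. ∎

### 7.7. Proof of Theorem 5

*(a)* The decoder runs the estimators on a sample generated from their own predictions, in which a few true observations are inserted. The change of measure below is in the spirit of channel simulation (Harsha et al., 2010). We may assume that the $\hat s_k$ are not randomized.

For $I\subset\{1,\dots,n\}$ and $z=(z_k)_{k\in I}$, generate $Y_1,\dots,Y_n$ recursively. Writing $q_k=\hat s_{k-1}(Y_1,\dots,Y_{k-1})$, set $Y_k=z_k$ if $k\in I$, and draw $Y_k$ from $q_k$ otherwise. Let $\nu_{I,z}$ be the law of $Y$, and let $\bar q=n^{-1}\sum_kq_k$.

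Fix $s$, an $n$-sample $X$ from $s$, and $D=1+\sum_{k<n}\mathbb E_s[h^2(s,\hat s_k)]$. Given $X$, we define two laws for $(I,Y)$.

- Under $\nu_X$, each index belongs to $I$ independently with probability $1/n$, and $Y$ has law $\nu_{I,X_I}$.
- Under $\kappa_X$, let $A_k=\{s>4q_k\}$. If $X_k\in A_k$, put $k$ in $I$ and set $Y_k=X_k$. Otherwise draw $Y_k$ from $P_s(\cdot\mid A_k^c)$.

In the second construction, $X_k$ is independent of $Y_1,\dots,Y_{k-1}$. After averaging over $X$, the sequence $Y$ is therefore an i.i.d. sample from $s$. By convexity and (4),
$$\mathbb E[h^2(s,\bar q)]\le D/n\qquad\text{and}\qquad\mathbb E|I|\le8D.$$
Moreover, (3), (4) and $P_{q_k}(A_k)\le P_s(A_k)$ give
$$P_s(A_k^c)\,\mathrm{KL}\big(P_s(\cdot\mid A_k^c),P_{q_k}\big)\le\int_{A_k^c}s\log\frac s{q_k}\,d\mu+P_s(A_k)\le15h^2(s,q_k).$$
By the chain rule,
$$\mathbb E[\mathrm{KL}(\kappa_X,\nu_X)]\le8D\log n+n\log\frac n{n-1}+15D\le CD\log n.$$

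By Markov's inequality, the following holds with probability at least $1/2$ over $X$. We have $\mathrm{KL}(\kappa_X,\nu_X)\le CD\log n$, and $\kappa_X(G)\ge1/2$ for the event
$$G=\{|I|\le192D,\ h^2(s,\bar q)\le24D/n\}.$$
The data processing inequality then gives
$$\log\frac1{\nu_X(G)}\le2\,\mathrm{KL}(\kappa_X,\nu_X)+2\log2.$$
Hence, for $d=\lceil CD\rceil$, there is a set $I$ with
$$|I|\le d\qquad\text{and}\qquad\nu_{I,X_I}\big(h^2(s,\bar q)\le d/n\big)\ge n^{-d}.\tag{12}$$

We may assume that $d\le n$, since the degree never exceeds $n$. Given $(I,z,d)$, the decoder scans a fixed dense sequence of densities. It keeps a term $t$ if
$$\nu_{I,z}\big(h(t,\bar q)\le2\sqrt{d/n}\big)\ge n^{-d}$$
and $t$ is at distance greater than $4\sqrt{d/n}$ from all the terms already kept. The corresponding events are disjoint, so at most $n^d$ terms are kept.

Under (12), any term within $\sqrt{d/n}$ of $s$ passes the first test. Some kept term is therefore within $5\sqrt{d/n}$ of $s$. A word of length $Cd\log n$ encodes $d$, $I$ and the rank of this term, which proves (a).

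*(b)* Let $k=\lceil\log_2n\rceil$, and split the first $kn$ observations into $k$ blocks of size $n$. For each $d\ge1$, decode every subsequence of length at most $d$ of every block, with every word of length at most $d\log n$. This produces at most $n^{Cd}$ candidates, to which we give the weight $\Delta=d+Cd\log n$.

With probability at least $1-1/n$, some candidate of level $d=d_\Phi(s,n)$ has squared distance at most $d/n$ from $s$. Lemma 1, applied to the other $kn$ observations, gives the result. ∎
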